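# Termination of Kohn's algorithm by passing to a generic point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Nicoara proved that subellipticity, termination of Kohn's algorithm and finite D'Angelo type are equivalent for pseudoconvex domains with quasianalytic Denjoy–Carleman boundary. We give an elementary proof of her implication from finite type to termination. Instead of studying the zero set of the multipliers, we compute modulo a minimal prime containing them. The argument needs only calculus and textbook algebra. It does not use quasianalyticity, so it applies to every smooth pseudoconvex boundary.

## 1. Statement and background

Let $\Omega\subset\mathbb C^n$ be pseudoconvex with smooth defining function $r$. Let $x_0\in b\Omega$ and $1\le q\le n-1$. (For $q=n$ the three conditions below always hold.) For $0\le j\le n-q$ put
$$\Theta(f_1,\dots,f_j)=\partial f_1\wedge\dots\wedge\partial f_j\wedge\partial r\wedge\bar\partial r\wedge(\partial\bar\partial r)^{n-q-j}.$$
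The *real radical* of an ideal of smooth germs at $x_0$ consists of the germs $g$ with $|g|^m\le|f|$ near $x_0$, for some $m\geq1$ and some $f$ in the ideal. Kohn's ideals are defined as follows.

- $I_1$ is the real radical of the ideal generated by $r$ and the coefficients of $\Theta$ for $j=0$.
- $I_{k+1}$ is the real radical of the ideal generated by $I_k$ and the coefficients of all $\Theta(f_1,\dots,f_j)$ with $f_i\in I_k$.

It makes no difference whether germs are taken on $\mathbb C^n$ or on $b\Omega$. Indeed, $r\in I_1$, the boundary values of $\Theta$ depend only on those of the $f_i$, and $|g|^m\le|f|$ on $b\Omega$ implies $|g|^{2m}\le C(|f|^2+r^2)$ nearby.

The order of contact of $q$-dimensional varieties is measured by the D'Angelo type [D],
$$\Delta_q(x_0)=\inf_\Lambda\ \sup_\gamma\ \frac{\operatorname{ord}(r\circ\gamma)}{\operatorname{ord}(\gamma-x_0)}.$$
Here $\Lambda$ runs over complex affine $(n-q+1)$-planes through $x_0$, and $\gamma$ over nonconstant holomorphic germs $(\mathbb C,0)\to(\Lambda,x_0)$.

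**Theorem.** *The following are equivalent.*

*(i) The $\bar\partial$-Neumann problem for $(p,q)$-forms is subelliptic near $x_0$.*

*(ii) $1\in I_k$ for some $k$.*

*(iii) $\Delta_q(x_0)<\infty$.*

Condition (i) is open. So if these conditions hold at $x_0$, they hold at all boundary points of a neighbourhood $\tilde U$. Taking $r$ in a Denjoy–Carleman class gives the Main Theorem of [N1].

As in [N1], we quote two classical implications, both valid for smooth pseudoconvex boundaries.

- (ii)⇒(i) is due to Kohn [K, Theorem 1.21].
- (i)⇒(iii) is due to Catlin [C1]. For $q>1$ he bounds his own type $D_q$ (see [C2]), and $\Delta_q\le D_q$ by [BN].

The contribution of [N1] is (iii)⇒(ii), which we prove in §§2–5.

### Previous results

Kohn [K] proved the real-analytic case, using a theorem of Diederich and Fornæss [DF]. Another proof is in [N3]. Catlin [C2] proved that finite type implies subellipticity for smooth boundaries, without the algorithm. Siu [S] and Kim–Zaitsev [KZ] obtained effective termination for domains defined by sums of squared moduli of holomorphic functions.

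The only proof I know of the Denjoy–Carleman case is [N1]. It uses:

- Łojasiewicz inequalities, topological Noetherianity and uniformization, all obtained from resolution of singularities [BM];
- a Nullstellensatz and density of smooth points;
- quasicoherence of the multiplier sheaves [N2];
- the Bedford–Fornæss theorem [BF];
- openness of finite type [D].

The smooth case is stated in [N1] as the Kohn conjecture. I know of no earlier proof of it, but I could not search the literature.

### What is new

Our proof of (iii)⇒(ii) uses none of these results. The main new point is that a minimal prime over the multipliers is still closed under Kohn's operations, and that pseudoconvexity can be used modulo this prime (Lemmas 1 and 2). Like [N1], the proof gives no effective bound.

We use four textbook facts.

**(T1)** A proper radical ideal $I$ has a minimal prime $\mathfrak p$ over it. For each $f\in\mathfrak p$ there is $g\notin\mathfrak p$ with $gf\in I$. (Localize at $\mathfrak p$.)

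**(T2)** If a subset of a field is closed under sums and products, contains all squares, and omits $-1$, then its elements are nonnegative in some ordering of the field (Artin–Schreier).

**(T3)** For a field $F$, the quotient of $F[[\zeta_1,\dots,\zeta_q]]$ by $q-1$ nonunits has positive Krull dimension.

**(T4)** An ideal of infinite codimension in $\mathbb C[[z]]$ vanishes on a nonzero formal curve $\gamma\in(\tau\mathbb C[[\tau]])^n$. (Choose a one-dimensional prime containing it and normalize the quotient.)

**Borrowed ideas.** Lemma 3(a) is Kohn's linear algebra. Taking brackets of Levi-null fields and complexifying an orbit is the strategy of [DF], and I recall formal versions in work of Huang–Yin and of Zaitsev. Lemma 4 is a formal version of Nagano's orbit theorem. Lemma 2 extends the usual proof of Glaeser's inequality. Section 5 uses Macaulay duality and is in the spirit of D'Angelo's openness theorem. We prove each of these steps.

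## 2. The generic point

**Assume from now on that $1\notin I_k$ for all $k$.** We shall show that $\Delta_q(x_0)=\infty$.

Take $x_0=0$. Multiplying $r$ by a positive function multiplies each $\Theta$ by a unit modulo $r$, so it changes neither $I_k$ nor $\Delta_q$. After a complex linear change of coordinates we may therefore assume
$$r=\operatorname{Re}z_n-\psi(z_1,\dots,z_{n-1},\operatorname{Im}z_n).$$
All level sets of $r$ near $0$ are then translates of $b\Omega$, and hence pseudoconvex.

Let $A$ be the ring of real smooth germs at $0$, and let $I=A\cap\bigcup_k I_k$. Each $I_k$ contains the real and imaginary parts of its elements. So $I$ is a proper ideal containing $r$, with two properties.

**(R)** If $h\in A$, $f_1,\dots,f_l\in I$ and $|h|^m\le C\sum|f_i|$ near $0$, then $h\in I$.

**(D)** If $f_1,\dots,f_j\in I$ and $0\le j\le n-q$, then the real and imaginary parts of the coefficients of $\Theta(f_1,\dots,f_j)$ lie in $I$.

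By squaring, (R) is equivalent to its special case $|h|^m\le|f|$.

**Lemma 1.** *Some prime ideal $\mathfrak p\subset A$ contains $r$ and satisfies (R) and (D).*

*Proof.* By (R), $I$ is radical. Take $\mathfrak p$ as in (T1).

Suppose $|h|^m\le|f|$ with $f\in\mathfrak p$. Choose $g\notin\mathfrak p$ with $gf\in I$. Then $|gh|^m\le|g^mf|$, so $gh\in I$ and $h\in\mathfrak p$. This proves (R).

Given $f_1,\dots,f_j\in\mathfrak p$, choose one $g\notin\mathfrak p$ with all $gf_i\in I$. Modulo $\mathfrak p$,
$$0\equiv\Theta(gf_1,\dots,gf_j)\equiv g^j\,\Theta(f_1,\dots,f_j).$$
This proves (D). ∎

Let $K\supset\mathbb R$ be the fraction field of $A/\mathfrak p$. Write $f(\mathfrak p)\in K$ for the class of $f$, and call it the *value of $f$ at $\mathfrak p$*. Vector fields and forms are evaluated coefficientwise. We never use the zero set of $\mathfrak p$, which may be just $\{0\}$. This is why flat functions cause no difficulty.

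Consider the elements $f(\mathfrak p)/g(\mathfrak p)^2$ with $f\ge0$ and $g\notin\mathfrak p$. They are closed under sums and products and include all squares. They omit $-1$, because $f+g^2\in\mathfrak p$ would force $g\in\mathfrak p$ by (R). By (T2) we can order $K$ so that
$$f\ge0\text{ near }0\quad\Longrightarrow\quad f(\mathfrak p)\ge0.\tag{1}$$
Put $F=K(i)$, with its natural conjugation. Identify $K^{2n}$ with $F^n$, so that the complex structure $J$ is multiplication by $i$.

The *Taylor series at $\mathfrak p$* of $f\in A$ is
$$\hat f(y)=\sum_\alpha\frac{(\partial^\alpha f)(\mathfrak p)}{\alpha!}\,y^\alpha\in K[[y_1,\dots,y_{2n}]].$$
The map $f\mapsto\hat f$ is a ring homomorphism commuting with partial derivatives. We apply it coefficientwise to vector fields and forms.

**Lemma 2 (parity).** *Let $Q(x,\xi)=\sum Q_{ab}(x)\xi_a\xi_b$, with $Q_{ab}\in A$, be nonnegative for $x$ near $0$ and all $\xi\in\mathbb R^N$. If $\gamma\in(\tau K[[\tau]])^{2n}$ and $\xi\in K[[\tau]]^N$, then the series $\hat Q(\gamma(\tau),\xi(\tau))$ cannot have odd order.*

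*Proof.* Suppose it has odd order $m$. Truncate $\gamma$ and $\xi$ after degree $m$. Then replace them by $\gamma(c\tau)$ and $c\,\xi(c\tau)$, where $c$ is a common denominator of their coefficients. The order is still $m$, and the coefficients now lie in $A/\mathfrak p$.

Lift the coefficients to $A$. This gives smooth maps $\gamma(x,\tau)$ and $\xi(x,\tau)$ with $\gamma(x,0)=0$. For $(x,\tau)$ near $(0,0)$, Taylor's formula in $\tau$ gives
$$0\le Q\big(x+\gamma(x,\tau),\xi(x,\tau)\big)\le\sum_{j=0}^m a_j(x)\tau^j+C\tau^{m+1},\qquad a_j\in A.$$
By the chain rule, $a_j(\mathfrak p)$ is the coefficient of $\tau^j$ in the formal series. Thus $a_0,\dots,a_{m-1}\in\mathfrak p$ and $a_m\notin\mathfrak p$.

Put $\tau=-\varepsilon a_m(x)$, with a small constant $\varepsilon>0$. Since $m$ is odd, we get
$$\tfrac12\varepsilon^m|a_m|^{m+1}\le\sum_{j<m}|a_j|\quad\text{near }0.$$
By (R), $a_m\in\mathfrak p$, a contradiction. ∎

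Taking $N=1$, $\xi=1$ and $\gamma$ a coordinate line gives
$$f\in\mathfrak p,\ f\ge0\quad\Longrightarrow\quad\text{all first derivatives of $f$ lie in }\mathfrak p.\tag{2}$$

## 3. Levi-null vector fields

All vector fields are real. For a real function or formal series $u$, put
$$\theta_u(X)=-(JX)u,\qquad\omega_u=d\theta_u=2i\partial\bar\partial u,\qquad\lambda_u(X)=\omega_u(X,JX).$$
The formula for $d\theta_u$ and the $J$-invariance of $\omega_u$ give
$$\omega_u(X,Y)=X\theta_u(Y)-Y\theta_u(X)-\theta_u([X,Y]),\tag{3}$$
$$\lambda_u(W)=W^2u+(JW)^2u-\theta_u([W,JW]),\tag{4}$$
$$4\omega_u(X,Y)=\lambda_u(JX+Y)-\lambda_u(JX-Y).\tag{5}$$
We omit the subscript when $u=r$.

Call $X$ *horizontal* if $Xr=\theta(X)=0$ identically. With $\nu=\nabla r/|\nabla r|^2$, the map
$$\pi X=X-(Xr)\nu-\theta(X)J\nu$$
projects onto the horizontal fields. Pseudoconvexity of the level sets says that
$$Q(x,\xi):=\lambda(\pi\xi)=\lambda(\xi)+dr(\xi)\,\beta_1(\xi)+\theta(\xi)\,\beta_2(\xi)\ \ge0.\tag{6}$$
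Here $\beta_1,\beta_2$ are smooth $1$-forms obtained by expanding $\lambda(\pi\xi)$.

Evaluating all forms at $\mathfrak p$, define subspaces of $K^{2n}$:
$$H=\ker dr\cap\ker\theta,\qquad\mathcal N=\{v\in H:\omega(v,H)=0\},$$
$$T=\bigcap_{f\in\mathfrak p}\ker df,\qquad E=\mathcal N\cap T\cap JT.$$
The spaces $H$, $\mathcal N$ and $E$ are $F$-subspaces. The values of horizontal fields span $H$, since $\pi(\mathfrak p)$ projects onto $H$. A smooth field $X$ has $X(\mathfrak p)\in T$ exactly when it maps the ideal $\mathfrak p$ into itself.

**Lemma 3.** *(a) $\dim_FE\ge q$.*

*(b) The germs of smooth fields $X$ with $X(\mathfrak p)\in T\cap\mathcal N$ form a Lie algebra.*

*Proof.* (a) Diagonalize the Hermitian Levi form on $H=\ker\partial r$. At $\mathfrak p$, modulo $\partial r$ and $\bar\partial r$, this gives
$$\partial\bar\partial r=\sum_{a=1}^\rho c_a\,\eta_a\wedge\bar\eta_a,$$
where $c_a\ne0$ and the $(1,0)$-covectors $\partial r,\eta_1,\dots,\eta_\rho$ are independent. Property (D) with $j=0$ forces $\rho<n-q$.

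The space $E$ is the common kernel of $\partial r$, the $\eta_a$, and all $\partial f$ with $f\in\mathfrak p$. Suppose $\dim_FE<q$, and put $j=n-q-\rho$. Then there are $f_1,\dots,f_j\in\mathfrak p$ such that $\partial f_1,\dots,\partial f_j,\partial r,\eta_1,\dots,\eta_\rho$ are independent. Hence $\Theta(f_1,\dots,f_j)(\mathfrak p)\ne0$, contradicting (D).

(b) Let $X,Y$ be such fields. Both preserve $\mathfrak p$, so $[X,Y]$ does too. For the same reason, adding a field with coefficients in $\mathfrak p$ to $X$ or $Y$ does not change $[X,Y](\mathfrak p)$. We may therefore replace $X,Y$ by $\pi X,\pi Y$ and assume they are horizontal.

Let $Z$ be horizontal. The functions $\omega(X,Y)$, $\omega(X,Z)$ and $\omega(Y,Z)$ lie in $\mathfrak p$. By (3), the values of $[X,Y]$, $[X,Z]$ and $[Y,Z]$ lie in $H$. Since $d\omega=0$,
$$\omega([X,Y],Z)=X\omega(Y,Z)-Y\omega(X,Z)+\omega([X,Z],Y)-\omega([Y,Z],X)+Z\omega(X,Y).$$
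The first two terms on the right lie in $\mathfrak p$ because $X,Y$ preserve $\mathfrak p$. The next two do because $X(\mathfrak p),Y(\mathfrak p)\in\mathcal N$. The last does by (5) and (2), since $\lambda(JX\pm Y)$ are nonnegative elements of $\mathfrak p$. Hence $[X,Y](\mathfrak p)\in\mathcal N$. ∎

## 4. A formal complex manifold at $\mathfrak p$

Let $\mathfrak e$ be the space of smooth fields with $X(\mathfrak p)\in E$. It is $J$-invariant, and clearing denominators shows that its values span $E$. Let $\mathfrak l$ be the real Lie algebra it generates. By Lemma 3(b), each $X\in\mathfrak l$ preserves $\mathfrak p$ and satisfies $\theta(X)\in\mathfrak p$.

Choose $X_1,\dots,X_d\in\mathfrak l$ whose values form a basis of the $K$-span of all values of $\mathfrak l$. Let $s=(s_1,\dots,s_d)$.

**Lemma 4 (the orbit).** *There is a formal map $\sigma(s)=\sum s_jX_j(\mathfrak p)+\cdots\in K[[s]]^{2n}$ with the following properties.*

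*(a) $\hat f\circ\sigma=0$ for all $f\in\mathfrak p$.*

*(b) There is a Lie algebra homomorphism $X\mapsto X'$ from $\mathfrak l$ to formal fields in $s$ such that $d\sigma(X')=\hat X\circ\sigma$. The fields $X_1',\dots,X_d'$ form a basis of the formal fields over $K[[s]]$.*

*Proof.* By Leibniz's rule,
$$G\longmapsto\sum_\alpha(\hat X_1^{\alpha_1}\cdots\hat X_d^{\alpha_d}G)(0)\,\frac{s^\alpha}{\alpha!}$$
is a local $K$-algebra homomorphism $K[[y]]\to K[[s]]$. It is therefore a substitution $G\mapsto G\circ\sigma$. The linear part of $\sigma$ is as stated and is injective, so the substitution is onto. Part (a) holds because the $X_j$ preserve $\mathfrak p$.

Suppose $G\circ\sigma=0$. We show by induction on $m$ that
$$(\hat Y_1\cdots\hat Y_mG)(0)=0\qquad\text{for all }Y_1,\dots,Y_m\in\mathfrak l.$$
The case $m=0$ is clear. By the inductive hypothesis the expression is symmetric in the $Y_i$, since a commutator shortens the word. It depends on $Y_1$ only through $Y_1(\mathfrak p)$, and does so $K$-linearly. By symmetry the same holds for every $Y_i$. It thus suffices to consider ordered words in $X_1,\dots,X_d$, and these give zero because $G\circ\sigma=0$.

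So each $\hat X$ with $X\in\mathfrak l$ preserves the kernel of the substitution and induces a derivation $X'$ of $K[[s]]$. This construction respects brackets. Finally $X_j'(0)=\partial_{s_j}$, so the $X_j'$ form a basis. ∎

Regard $\sigma$ as an element of $F[[s]]^n$ and complexify the parameter. That is, put
$$\zeta=s+it,\qquad\Phi=\sigma(\zeta),\qquad u=\hat r\circ\Phi\in K[[s,t]].$$
On the parameter space $J\partial_{s_j}=\partial_{t_j}$. Since $\Phi$ is formally holomorphic, $\theta_u,\omega_u,\lambda_u$ are the pullbacks of $\hat\theta,\hat\omega,\hat\lambda$.

**Lemma 5.** $u=0$.

*Proof.* Let $\mathfrak t$ be the ideal $(t_1,\dots,t_d)$. We first record what pseudoconvexity gives.

**(∗)** *Let $m$ be odd and let $W$ be a formal field. If $Wu,(JW)u\in\mathfrak t^{m+1}$ and $\lambda_u(W)\in\mathfrak t^m$, then $\lambda_u(W)\in\mathfrak t^{m+1}$.*

By (6), $G=\hat Q(\Phi,d\Phi(W))$ is congruent to $\lambda_u(W)$ modulo $\mathfrak t^{m+1}$. Suppose $G\notin\mathfrak t^{m+1}$. Among its terms of degree $m$ in $t$, let $P(s,t)$ be the sum of those of lowest degree $e$ in $s$. Choose $a,b\in K^d$ with $P(a,b)\ne0$. Then $G(a\tau^2,b\tau^{2e+1})$ has the odd order $2e+m(2e+1)$. This contradicts Lemma 2 and proves (∗).

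We now prove $u\in\mathfrak t^k$ for all $k\ge2$ by induction.

*Start.* Lemma 4(a) gives $u(s,0)=0$. For $X\in\mathfrak l$ it also gives
$$\theta_u(X')|_{t=0}=\widehat{\theta(X)}\circ\sigma=0.$$
Since the $X_j'$ form a basis, all $\partial_{t_j}u$ vanish at $t=0$. Thus $u\in\mathfrak t^2$.

*Step for odd $k\ge3$.* Suppose $u\in\mathfrak t^k$. Let $W=\sum b_j\partial_{t_j}$ with constant $b\in K^d$. By (4), $\lambda_u(W)\equiv W^2u$ modulo $\mathfrak t^k$. Applying (∗) with $m=k-2$ gives $W^2u\in\mathfrak t^{k-1}$ for every $b$. The part of $u$ of degree $k$ in $t$ therefore has zero Hessian in $t$, so it vanishes.

*Step for even $k\ge2$.* Suppose $u\in\mathfrak t^k$. Consider the $K[[s]]$-module
$$\mathfrak d=\Big\{X=\sum a_j(s)\partial_{s_j}:\ (JX)u\in\mathfrak t^k\Big\}.$$
Fields of the form $\sum a_j(s)\partial_{s_j}$ preserve every power of $\mathfrak t$.

First, $\mathfrak d$ is closed under brackets. Let $X,Y\in\mathfrak d$ and $W=JX\pm Y$. Then $Wu,(JW)u\in\mathfrak t^k$, so $\lambda_u(W)\in\mathfrak t^{k-1}$ by (4). By (∗), $\lambda_u(W)\in\mathfrak t^k$. Now (5) gives $\omega_u(X,Y)\in\mathfrak t^k$, and (3) gives $\theta_u([X,Y])\in\mathfrak t^k$.

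Second, $X'\in\mathfrak d$ for every $X\in\mathfrak e$. Write $X'=\sum a_j\partial_{s_j}$ and $(JX)'=\sum b_j\partial_{s_j}$. Since $d\sigma((JX)')=i\,d\sigma(X')$, we have
$$\sum_j(a_j+ib_j)\,\partial_{s_j}\sigma=0.$$
Substituting $\zeta$ for $s$ and using the chain rule gives
$$\sum_j(a_j+ib_j)(\zeta)\,\frac{\partial u}{\partial\zeta_j}=0.$$
Here $\partial_{s_j}u\in\mathfrak t^k$ and $\partial_{t_j}u\in\mathfrak t^{k-1}$. So modulo $\mathfrak t^k$ the identity says $\sum(a_j+ib_j)(s)\,\partial_{t_j}u\equiv0$. Its real part says $X'\in\mathfrak d$.

Since $\mathfrak e$ generates $\mathfrak l$, the module $\mathfrak d$ contains the basis $X_1',\dots,X_d'$. Thus every $\partial_{t_j}u$ lies in $\mathfrak t^k$, and $u\in\mathfrak t^{k+1}$. ∎

The image of $d\Phi(0)$ contains $E$, so its rank over $F$ is at least $q$ by Lemma 3(a). Set all but $q$ suitable variables equal to zero. We obtain a formal immersion $\Phi\in F[[\zeta_1,\dots,\zeta_q]]^n$ with $\Phi(0)=0$ and
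$$\sum_{\alpha,\beta}r_{\alpha\beta}(\mathfrak p)\,\Phi^\alpha\,\overline{\Phi}^{\,\beta}=0,\qquad\text{where }r_{\alpha\beta}=\frac{\partial_z^\alpha\partial_{\bar z}^\beta r}{\alpha!\,\beta!}.\tag{7}$$

## 5. Return to the origin

Call $a\in F$ *finite* if $|a|^2=a\bar a$ is bounded by a real number. By completeness of $\mathbb R$, a finite $a$ has a unique *standard part* $\operatorname{st}a\in\mathbb C$ such that $|a-\operatorname{st}a|^2<\varepsilon$ for all real $\varepsilon>0$. On the ring of finite elements, $\operatorname{st}$ is a $\mathbb C$-algebra homomorphism commuting with conjugation. Applying (1) to $\varepsilon\pm(f-f(0))$ shows that
$$\operatorname{st}f(\mathfrak p)=f(0)\qquad(f\in A).\tag{8}$$

The coefficients of $\Phi$ need not be finite. We therefore take standard parts of linear functionals, which can be normalized. A *jet functional* on a power series ring is a finite linear combination of the coefficient functionals. In the variables $z$, we identify a jet functional $\mu$ with the finitely supported family $\mu_\alpha=\mu(z^\alpha)$.

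Fix any plane $\Lambda=\{w_1=\dots=w_{q-1}=0\}$, where the $w_j$ are independent linear forms on $\mathbb C^n$. Let $U$ be the space of jet functionals on $F[[z]]$ of the form
$$g\mapsto\ell(g\circ\Phi),$$
where $\ell$ is a jet functional on $F[[\zeta]]$ annihilating the ideal $(w_1\circ\Phi,\dots,w_{q-1}\circ\Phi)$. It has three properties.

**(a)** $U$ is infinite-dimensional. Indeed, by (T3) the functionals $\ell$ form an infinite-dimensional space, and $g\mapsto g\circ\Phi$ is onto because $\Phi$ is an immersion.

**(b)** If $\mu\in U$, then $\mu(w_j)=0$ for all $j$, and each functional $g\mapsto\mu(z_kg)$ lies in $U$. This is immediate from the definition.

**(c)** For $\mu,\mu'\in U$ we have $\sum r_{\alpha\beta}(\mathfrak p)\,\mu_\alpha\overline{\mu'_\beta}=0$. Indeed, this sum is a linear combination of the coefficients of the monomials $\zeta^a\bar\zeta^b$ in (7).

Define a complex vector space of jet functionals on $\mathbb C[[z]]$ by
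$$U_0=\{(\operatorname{st}\mu_\alpha)_\alpha:\ \mu\in U\text{ and every }\mu_\alpha\text{ is finite}\}.$$
It inherits (b). By (8), it inherits (c) with $r_{\alpha\beta}(0)$ in place of $r_{\alpha\beta}(\mathfrak p)$.

It also inherits (a). Write $m$ independent elements of $U$ as the rows of a matrix, which has finitely many nonzero columns. Multiply on the left by the inverse of an $m\times m$ submatrix with largest $|\det|^2$. By Cramer's rule every entry $a$ now satisfies $|a|^2\le1$. The new matrix contains an identity block, so the standard parts of its rows are $m$ independent elements of $U_0$.

Let $\mathfrak b\subset\mathbb C[[z]]$ be the common kernel of $U_0$. By (b), and because each functional involves only finitely many coefficients, $\mathfrak b$ is an ideal containing the $w_j$. By (a) it has infinite codimension. By (T4) it vanishes on a nonzero formal curve $\gamma$, which necessarily lies in $\Lambda$.

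The space $\mathbb C[[z]]$ is the full algebraic dual of the space of jet functionals. Hence every jet functional annihilating $\mathfrak b$ belongs to $U_0$. In particular, $U_0$ contains
$$g\mapsto\text{the coefficient of }\tau^a\text{ in }g(\gamma(\tau))$$
for every $a$. Applying (c) to all pairs of these functionals gives
$$\sum_{\alpha,\beta}r_{\alpha\beta}(0)\,\gamma(\tau)^\alpha\,\overline{\gamma(\tau)}^{\,\beta}=0\quad\text{in }\mathbb C[[\tau,\bar\tau]].$$

Let $\gamma_N$ be the truncation of $\gamma$ after degree $N$. It is a polynomial curve in $\Lambda$ with $\operatorname{ord}(r\circ\gamma_N)>N$, and $\operatorname{ord}\gamma_N=\operatorname{ord}\gamma$ for large $N$. Since $\Lambda$ was arbitrary, $\Delta_q(0)=\infty$.

This proves (iii)⇒(ii), and with it the Theorem. ∎

## Appendix: actual complex manifolds in the quasianalytic case

Nothing above depends on this appendix. The argument of [N1] has a by-product beyond its statement about D'Angelo type, and we recover it for completeness.

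*If $r$ lies in a quasianalytic Denjoy–Carleman class $\mathcal C$ closed under differentiation and (ii) fails, then $b\Omega$ contains $q$-dimensional complex manifolds arbitrarily near $x_0$.*

This is false for general smooth boundaries. For this statement only, we use three of the outside results used in [N1].

1. Decreasing sequences of zero sets of $\mathcal C$-functions stabilize on compact sets [BM, Theorem 6.1].
2. If $f,g\in\mathcal C$ and $g$ vanishes on the zeros of $f$ near $x_0$, then $|g|^m\le C|f|$ near $x_0$ for some $m,C$ [BM, Theorem 6.3].
3. If the tangent spaces of a smooth submanifold $M\subset b\Omega$ all contain Levi-null complex $q$-planes, then $b\Omega$ contains complex $q$-manifolds arbitrarily near $M$ [BF, Theorem 3].

*Proof.* Take small balls $B'\Subset B$ about $x_0$. Let $\mathcal J$ consist of the real functions in $\mathcal C(B)$ whose germs lie in $I$. Let $Z$ be their common zero set in $B'$, so that $x_0\in Z\subset b\Omega$. By result 1 and sums of squares, a single $f\in\mathcal J$ defines $Z$. By result 2 and (R), every real function in $\mathcal C(B)$ vanishing on $Z$ lies in $\mathcal J$.

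Choose $x\in Z$ and $f_1,\dots,f_k\in\mathcal J$ with independent differentials at $x$, with $k$ as large as possible. They define a $\mathcal C$-manifold $M$ near $x$. For $g\in\mathcal J$, the coefficients of $df_1\wedge\dots\wedge df_k\wedge dg$ vanish on $Z$, so they lie in $\mathcal J$.

As operators on $g$, these coefficients are vector fields that preserve $\mathcal J$ and span $TM$ near $x$. Hence $f|_M$ is flat at $x$, and quasianalyticity gives $Z=M$ near $x$. By (D), the computation in Lemma 3(a) applies at each point of $M$ near $x$. Result 3 finishes the proof. ∎
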